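\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\mr}{{\mathbb R}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\mch}{{\mathcal H}}
\newcommand{\mcu}{{\mathcal U}}
\newcommand{\mcn}{{\mathcal N}}
\newcommand{\mcd}{{\mathcal D}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dvol}{d\operatorname{vol}}

\title[Inverse Scattering at One Energy]{Inverse Scattering at One Energy on Asymptotically Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

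\begin{document}
\maketitle

\section{Introduction}\label{intro}

We prove that an asymptotically hyperbolic manifold is determined up to isometry by its scattering matrix \emph{at a single energy}, and that it suffices to know this operator on an arbitrarily small open subset of the boundary at infinity. The result, Theorem \ref{main} below, holds in every dimension and for every energy in the interior of the continuous spectrum. Nothing is assumed about topology, trapped geodesics or analyticity.

These manifolds are complete, admit a smooth conformal compactification, and have curvature tending to $-1$ at infinity. Their resolvent was constructed by Mazzeo and Melrose \cite{MM}, and their scattering matrix was studied in \cite{JS,GZ}. S\'a Barreto \cite{SB} combined radiation fields with the boundary control method to show that the scattering matrices \emph{at all energies} determine the manifold, see also \cite{IK}. Hora and S\'a Barreto \cite{HS} localized that theorem to an open subset of the boundary. Both proofs pass through the wave equation, and so need all energies.

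At one energy the problem is elliptic, and is an analogue of the anisotropic Calder\'on problem. Joshi and S\'a Barreto \cite{JS} recovered the Taylor series of the metric at the boundary, for energies outside a discrete set. Uniqueness in the interior has been known in the presence of additional structure, such as the Einstein equation \cite{GS} or separation of variables \cite{DKN,Go}. See also \cite{MT} for a connection with the conformal Laplacian. A recent preprint of OpenAI \cite{OA1}, continued in \cite{OA2}, treats the smooth Calder\'on problem at zero frequency on compact manifolds of dimension at least three. It does not cover our problem. Its argument begins by attaching a common region outside the boundary, which cannot be done at infinity, and it concerns a positive operator that annihilates constants.

The general plan of sections \ref{cont} to \ref{plocal} is that of \cite{OA1}. One builds a mixed Green kernel, solving the first equation in one variable and the second equation in the other. Its flux through a small sphere transfers solutions of one equation to solutions of the other. A bound for this transfer, cancellation of its first moments and interpolation then allow the spheres to shrink to points. We use none of the results of \cite{OA1,OA2}, and prove all that we need.

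Section \ref{state} contains the statements. Section \ref{cont} collects the continuation lemmas. The first two are variants of the product continuation of \cite{OA1}, which goes back to the common basis method of \cite{Ze}. The third is a quantitative form of Mazzeo's unique continuation theorem at infinity \cite{Ma}. In section \ref{mixed} we use it to construct the mixed kernel from Taylor series at the boundary alone, without any region where the metrics are known to agree.

In section \ref{energy} we bound the transfer. Where \cite{OA1} uses an analysis in spherical harmonics, we use a Morawetz type identity for the ultrahyperbolic equation satisfied by the mixed kernel, in an auxiliary conformal metric of negative curvature. The curvature enters much as it does in tensor tomography \cite{GK}. This argument allows potentials and applies to surfaces. The local uniqueness theorem follows in section \ref{plocal}.

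In section \ref{inverse} we solve the inverse problem. We recover the Taylor series as in \cite{JS}, but only modulo conformal changes, and this removes the exceptional energies. The manifolds are then matched by means of their Green kernels, as in \cite{LTU,OA1}. The conformal factor is controlled by the density of states, and finally eliminated by the maximum principle.

\section{Asymptotically Hyperbolic Manifolds and the Scattering Matrix}\label{state}

Let $X$ be a compact connected smooth manifold with boundary, of dimension $n+1\geq 2$. A metric $g$ on its interior $\mathring X$ is asymptotically hyperbolic if, for a boundary defining function $x$, the tensor $x^2g$ extends to a smooth metric on $X$ for which $|dx|=1$ at $\p X$. Each representative $h_0$ of the conformal class induced on $\p X$ determines $x$ near $\p X$, and a collar, such that
\begin{equation}\label{normal}
g=\frac{dx^2+h(x,y,dy)}{x^2},\qquad h|_{x=0}=h_0,
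\end{equation}
see \cite{Gr,JS}. We write $z=(x,y)$ and $z'=(x',y')$, and $\Delta_g$ is the nonnegative Laplacian.

Fix $\la\in\mr\setminus 0$ and set $\La=\frac{n^2}{4}+\la^2$. For $\varphi\in C^\infty(\p X)$ there is a unique $u$ with
\begin{equation}\label{scat}
(\Delta_g-\La)u=0,\qquad u=x^{\frac n2+i\la}f_++x^{\frac n2-i\la}f_-,\qquad f_\pm\in C^\infty(X),\quad f_+|_{\p X}=\varphi,
\end{equation}
see \cite{JS,GZ}. The scattering matrix is $A(\la)\varphi=f_-|_{\p X}$. We will prove

\begin{thm}\label{main}
Let $(X_1,g_1)$ and $(X_2,g_2)$ be connected asymptotically hyperbolic manifolds of dimension $n+1\geq2$, whose boundaries have a nonempty open subset $\Gamma$ in common. Let $A_j(\la)$ be their scattering matrices, defined with functions $x_j$ for which \eqref{normal} holds. Suppose that for one $\la\in\mr\setminus0$,
\[
A_1(\la)\varphi=A_2(\la)\varphi\ \text{ on }\Gamma,\quad\text{for all }\varphi\in C_0^\infty(\Gamma).
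\]
Then there is a diffeomorphism $\Psi:X_1\to X_2$, smooth up to the boundary, such that $\Psi=\Id$ on $\Gamma$ and $\Psi^*g_2=g_1$.
\end{thm}

This contains Theorem 8.1 of \cite{SB} and Theorem 1.3 of \cite{HS}, for connected manifolds.

The \emph{dilation by $\ell$} at a boundary point $y_*$ will mean the passage to coordinates $(x/\ell,(y-y_*)/\ell)$, after a linear change of $y$ that makes $h_0(y_*)$ Euclidean. In the new coordinates $x^2g$ tends to the Euclidean metric as $\ell\to0$, in $C^\infty$ on compact subsets of $\{x\geq0\}$. Thus elliptic estimates on balls of fixed $g$-radius are uniform up to infinity. We write $O(x^\infty)$ for quantities that vanish to infinite order at $x=0$ together with all their derivatives.

Let $\sigma=\frac n2-i\la$, and let $G$ be the kernel of $(\Delta_g-\sigma(n-\sigma))^{-1}$, continued from $\re\sigma>n$. There is no pole at this point, and $G(z,z')=G(z',z)$. We use the following facts from \cite{MM,Ma,JS,GZ}, see also section 6 of \cite{SB}.

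\smallskip\noindent
(R1) Up to the boundary, and off the diagonal,
\begin{equation}\label{green}
G=(xx')^\sigma v,\qquad v\in C^\infty,\qquad |\p^\alpha v|\leq C_\alpha|z-z'|^{-C_\alpha}.
\end{equation}
(R2) Let $E(z,y')=x^\sigma v(z,0,y')$ be the Eisenstein function. Under dilation by $\ell\to0$, uniformly in $y_*$, $G$ converges off the diagonal to the corresponding kernel of $\mathbb H^{n+1}$, and $\ell^\sigma E$ converges to a nonzero multiple of $x^\sigma(x^2+|y-y'|^2)^{-\sigma}$. The convergence is in $C^\infty$ on compact subsets of $\{x>0\}$, with $x'>0$ in the case of $G$.

\noindent
(R3) Off the diagonal, the kernel of $A(\la)$ with respect to $\dvol_{h_0}$ is $(2\sigma-n)v|_{x=x'=0}$. The kernel $\im G$ is smooth in $\mathring X\times\mathring X$, and
\begin{equation}\label{dos}
\nu(z):=|\im G(z,z)|=|\la|\int_{\p X}|E(z,y)|^2\,\dvol_{h_0}(y).
\end{equation}

We will have to allow potentials. Let $L=\Delta_g+q$, let $G$ be a Green kernel of $L$, and let $f$ be a real function. The \emph{conformal change by $f$} replaces $g$, $L$ and $G$ by $e^{2f}g$ and
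\begin{equation}\label{gauge}
L^f=e^{-\frac{n+3}2f}Le^{\frac{n-1}2f},\qquad G^f(z,z')=e^{-\frac{n-1}2(f(z)+f(z'))}G(z,z').
\end{equation}
Then $L^f$ is $\Delta_{e^{2f}g}$ plus a potential, and $G^f$ is a Green kernel of $L^f$. The main step is the following local theorem. We will apply it both at infinity and in the interior.

\begin{thm}\label{local}
In a neighborhood of $0$ in $\{x\geq0\}\subset\mr^{n+1}$, let $L_j=\Delta_{g_j}+q_j$, $j=1,2$, where the metrics $x^2g_j$ and the real functions $q_j$ are smooth up to $x=0$, and $g_1$ has the form \eqref{normal}. Let $G_j=(xx')^\sigma v_j$ be symmetric Green kernels of $L_j$ satisfying \eqref{green}, with the same $\sigma\in\mathbb C$. Assume that
\begin{enumerate}
\item $x^2(g_1-g_2)$ and $q_1-q_2$ are $O(x^\infty)$;
\item $v_1-v_2$ vanishes to infinite order at $\{x=x'=0,\ y\neq y'\}$;
\item $L_1$ has a real symmetric Green kernel $G_0$ which is bounded on the set of pairs at $g_1$-distance between $\frac12$ and $1$.
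\end{enumerate}
Then near $0$ there are a diffeomorphism $F=\Id+O(x^\infty)$ and a function $f=O(x^\infty)$ such that $F^*g_2=e^{2f}g_1$ and $F^*L_2=L_1^f$.
\end{thm}

\section{Continuation of Solutions in Two Variables}\label{cont}

\begin{lemma}\label{cross}
Let $B_j:\mch_j\to Y_j$ and $S_j:\mch_j\to Z_j$, $j=1,2$, be bounded operators between Hilbert spaces, such that
\begin{equation}\label{holder}
\|S_jv\|\leq C\|B_jv\|^{\theta_j}\|v\|^{1-\theta_j},\qquad 0<\theta_j<1,\quad\theta_1+\theta_2>1.
\end{equation}
Let $A_1\in\mch_1\otimes Y_2$ and $A_2\in Y_1\otimes\mch_2$ satisfy $(B_1\otimes1)A_1=(1\otimes B_2)A_2$. Then there are $K_l\in\mch_1\otimes\mch_2$ such that $(S_1\otimes S_2)K_l$ converges,
\[
(S_1\otimes B_2)K_l\to(S_1\otimes1)A_1\quad\text{and}\quad(B_1\otimes S_2)K_l\to(1\otimes S_2)A_2.
\]
The first limit has norm at most $C'(\|A_1\|+\|A_2\|)$, where $C'$ depends only on $C$, $\theta_j$ and a bound for $\|B_j\|$.
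\end{lemma}

\begin{proof}
We may assume that $\|B_j\|\leq1$. Let $\Pi_k$ be the spectral projector of $(B_1^*B_1)^{1/2}$ for $(2^{-k-1},2^{-k}]$, $k\geq0$, and set
\[
W_k=\Pi_k(B_1^*B_1)^{-1}B_1^*,\qquad M_k=(W_k\otimes1)A_2,\qquad K_l=\sum_{k\leq l}M_k.
\]
Then $\|W_k\|\leq2^{k+1}$, $\|S_1\Pi_k\|\leq C2^{-k\theta_1}$ and $(1\otimes B_2)M_k=(\Pi_k\otimes1)A_1$. By H\"older's inequality, \eqref{holder} remains true after tensoring with a Hilbert space. Hence
\begin{align*}
\|(S_1\otimes S_2)M_k\|&\leq C\|(S_1\otimes B_2)M_k\|^{\theta_2}\|(S_1\otimes1)M_k\|^{1-\theta_2}\\
&\leq C'2^{-k(\theta_1+\theta_2-1)}(\|A_1\|+\|A_2\|),
\end{align*}
which is summable. The second limit holds because $S_1$ vanishes on $\ker B_1$. Finally, $\sum B_1W_k$ is the projector $\Pi$ onto the closure of the range of $B_1$. We have $((1-\Pi)\otimes B_2)A_2=0$, and so $((1-\Pi)\otimes S_2)A_2=0$. This gives the third limit.
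\end{proof}

Let $L$ be a real second order elliptic operator whose principal symbol is given by a metric $g$. We call $\phi$ a \emph{Carleman weight} if $d\phi\neq0$ and $\Hess_g\phi$ has positive trace on every two-plane containing $\nabla\phi$. This condition is conformally invariant. It is H\"ormander's subellipticity condition, and by Theorem 28.2.3 of \cite{Ho},
\begin{equation}\label{carl}
\tau^3\|e^{\tau\phi}u\|^2+\tau\|e^{\tau\phi}\nabla u\|^2\leq C\|e^{\tau\phi}Lu\|^2,\qquad\tau\geq\tau_0,
\end{equation}
for $u$ supported in a fixed compact set. The constants are uniform over families of weights and operators which are bounded in $C^\infty$ and satisfy the hypotheses uniformly.

\begin{lemma}\label{hartogs}
Let $\phi_j$ be a Carleman weight for $L_j$ near $p_j$, with $\phi_j(p_j)=0$. If $L_{1,z}K=L_{2,z'}K=0$ in the part of a neighborhood of $(p_1,p_2)$ where $\phi_1(z)+\phi_2(z')>0$, then $K$ extends as a solution of both equations to a neighborhood of $(p_1,p_2)$.
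\end{lemma}

\begin{proof}
We omit the index $j$ when possible. For small $\beta>0$, the function $\psi=\phi-\beta\phi^2-\beta|z-p|^2$ is a Carleman weight on a small closed ball about $p$. Inside this ball, and for small $s>0$, let $\Omega=\{\phi>-s\}$ and $U=\{\phi>s+s^3\}$. Let $V$ be the component of $\{\psi>-s^3,\ \phi<s+2s^3\}$ that contains $p$. The gradient line of $\phi$ from $p$ reaches $U$ within $V$.

Take a cutoff supported in $\Omega\cap\{\phi<s+4s^3\}$ and equal to one on the part of the concentric half ball where $-s+s^3\leq\phi\leq s+3s^3$. On the support of its gradient, either $z\in U$ and $\psi\leq s-\beta s^2+Cs^3$, or else $\psi\leq-s-\beta s^2+Cs^3$. By \eqref{carl} and interior estimates, solutions in $\Omega$ satisfy
\[
\|u\|_{L^2(V)}\leq Ce^{\tau(s-\beta s^2+Cs^3)}\|u\|_{L^2(U)}+Ce^{-\tau(s+\beta s^2-Cs^3)}\|u\|_{L^2(\Omega)}.
\]
Let $\mch$ be the space of $L^2$ solutions in $\Omega$, and let $B$ and $S$ be the restrictions to $U$ and $V$. Optimizing in $\tau$ gives \eqref{holder} with $\theta>\frac12$ if $s$ is small.

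Apply Lemma \ref{cross} to the restrictions of $K$ to $\Omega_1\times U_2$ and $U_1\times\Omega_2$. We obtain a solution on $V_1\times V_2$ which equals $K$ on $V_1\times(V_2\cap U_2)$. By unique continuation for $L_{1,z}+L_{2,z'}$ along the gradient line of $\phi_2$, it equals $K$ on $\{\phi_1+\phi_2>0\}$ near $(p_1,p_2)$.
\end{proof}

At infinity we need the exponent in \eqref{holder} to be almost sharp. On the half-space write $y_1+ix=te^{i\vartheta}$, $0\leq\vartheta\leq\pi$, and for $\eta,\beta>0$ set
\begin{equation}\label{weight}
\phi=-\vartheta-\eta\sqrt\vartheta-\beta\log\frac{1+|z|^2}{t}\leq0,\qquad V_\alpha=\{\phi>-\alpha\}.
\end{equation}
For $\alpha<\pi$ the closure of $V_\alpha$ is a compact subset of $\{x\geq0\}$ which meets the boundary only where $y_1>0$. Let $\|u\|_\alpha$ be the norm of $x^{-N}u$ in $L^2(V_\alpha,\dvol_g)$.

\begin{lemma}\label{infty}
Let $\eta$ be small, let $\beta$ be small depending on $\eta$, and let $N\geq N_0(\eta,\beta,C_0)$. Suppose that $L=\Delta_g+q$, that $|q|\leq C_0$, and that $x^2g$ is sufficiently close to the Euclidean metric in $C^\infty(\overline{V_{\pi-\eta}})$. If $0<\alpha<\alpha'<\alpha''\leq\pi-2\eta$, then
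\begin{equation}\label{three}
\|u\|_\alpha\leq Ce^{\tau\alpha}\|Lu\|_{\alpha''}+Ce^{-\tau(\alpha'-\alpha)}\|u\|_{\alpha''},\qquad\tau\geq0,
\end{equation}
for all $u$ smooth in $x>0$. The constant is uniform in $L$.
\end{lemma}

\begin{proof}
On $V_{\pi-\eta}$ the function $x$ is comparable to $t\vartheta$. The Euclidean Hessian of $\vartheta$ has zero trace on planes containing $\nabla\vartheta$, so that of $-\vartheta-\eta\sqrt\vartheta$ has trace $\frac\eta4\vartheta^{-3/2}t^{-2}$. The derivatives of order $k$ of the logarithm in \eqref{weight} are $O(t^{-k})$. So, for small $\beta$ and with respect to $g$,
\[
|\nabla\phi|\geq c\sqrt\vartheta,\qquad|\nabla^k\phi|\leq C_k\sqrt\vartheta,\qquad\tr_\Pi\Hess\phi\geq c\sqrt\vartheta,
\]
the last for all planes $\Pi$ that make a small enough angle with $\nabla\phi$. The function $-\log x$ has bounded derivatives, and its Hessian has trace at least $\frac12$ on every plane.

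Let $\Phi=\tau\phi-N\log x$ and $\mu=|\nabla\Phi|$. Where $x$ is small, $\nabla\phi$ and $-\nabla\log x$ point in almost the same direction. Elsewhere $\tau\nabla\phi$ dominates, if $\tau$ is large compared with $N$. For such $\tau$, therefore, $\mu\geq cN$, $|\nabla^k\Phi|\leq C_k\mu$, and $\tr_\Pi\Hess\Phi\geq c\mu$ whenever $\Pi$ contains $\nabla\Phi$. The constants do not depend on $N$ or $\tau$.

Thus \eqref{carl} holds uniformly on balls of a fixed small $g$-radius, with the weight $e^\Phi$ and with $\mu$ as large parameter. Sum these estimates using a uniform partition of unity. If $N$ is large the commutators and $q$ are absorbed, and we get $\|e^\Phi u\|\leq C\|e^\Phi Lu\|$ for $u$ supported in $V_{\pi-2\eta}$ with $x^{-N}u$ and $x^{-N}Lu$ in $L^2$. Apply this to $\zeta(\phi)u$, where $\zeta=1$ on $[-\alpha',0]$ and $\zeta=0$ near $(-\infty,-\alpha'']$, and bound the commutator by interior estimates. This proves \eqref{three} for large $\tau$. For bounded $\tau$ it is trivial.
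\end{proof}

Dilating and letting $\tau\to\infty$, we recover the theorem of \cite{Ma} in the following form.

\begin{cor}\label{uc}
For an operator $L$ as in Theorem \ref{local} there is $N_*$ with the following property. If $Lu=0$ and $x^{-N_*}u\in L^2$ near a boundary point, then $u=0$ near that point.
\end{cor}

\section{The Mixed Kernel Near Infinity}\label{mixed}

In sections \ref{mixed} to \ref{plocal} we assume the hypotheses of Theorem \ref{local} and work near $0$. We write $g=g_1$, and $d$ and $B(p,\eps)$ denote its distance and balls.

\begin{prop}\label{start}
There are numbers $x_\eps>0$, for $0<\eps<1$, and a smooth function $K$ on the union of the sets $\{x'<x_\eps,\ \eps<d(z,z')<1\}$, such that $L_{1,z}K=L_{2,z'}K=0$ and $K-G_1=O(x^\infty)$ on each of these sets.
\end{prop}

\begin{proof}
Let $N_*$ be given by Corollary \ref{uc} for both operators. Call a local solution $K$ of the two equations \emph{admissible} at $(z,z')$ if it satisfies the following conditions.
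\begin{itemize}
\item If $x'\leq x$, then $K(z,\cdot)$ continues as a solution for $L_2$ along the vertical segment from $z'$ to the boundary, and $(K-G_1)(z,\cdot)\in (x')^{N_*}L^2$ near its foot.
\item If $x\leq x'$, then $K(\cdot,z')$ continues as a solution for $L_1$ along the vertical segment from $z$ to the boundary, and $(K-G_2)(\cdot,z')\in x^{N_*}L^2$ near its foot.
\end{itemize}
By Corollary \ref{uc}, two solutions that are admissible at a pair have the same value there. So it is enough to construct admissible solutions locally.

Dilate by $\ell=x'$ at $y'$. The pairs with $\eps<d<1$ then lie in a fixed compact set of pairs of distinct points of the open half-space. It suffices to treat a neighborhood, independent of $\ell$ and $y'$, of one such pair $(p,p')$, for all small $\ell$.

After a rigid motion in $y$ we may assume that $\vartheta(p)<\vartheta(p')$, that $\vartheta(p)<\frac\pi2$ if $x(p)\leq x(p')$, and that $\vartheta(p')>\frac\pi2$ if $x(p')\leq x(p)$. Indeed, $\cot\vartheta=y_1/x$. If the two heights are equal we put the plane $y_1=0$ between the points, and otherwise we translate it far away in the appropriate direction. Choose $\alpha_1>\vartheta(p)$, $\alpha_2>\pi-\vartheta(p')$ and a small $\eta$ with $\alpha_1+\alpha_2<\pi-3\eta$. Let $\phi_1$ be the weight \eqref{weight}, and let $\phi_2$ be its reflection in $y_1$. Put
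\[
\Omega_j=\{\phi_j>\eta-\pi\},\qquad U_j=\Omega_j\cap\{x=0\},\qquad V_j=\{\phi_j>-\alpha_j\}.
\]
If $\eta$ and $\beta$ are small, $V_1$ contains $p$, $V_2$ contains $p'$, and they contain the vertical segments required for admissibility near $(p,p')$. The sets $\overline{V_1}$ and $\overline{V_2}$ are disjoint, and so are $\overline{\Omega_1}$ and $\overline{U_2}$, and $\overline{\Omega_2}$ and $\overline{U_1}$.

Fix $N\geq\max(N_0,N_*)$, an integer $m>N+n+|\sigma|$, and $M$ such that $H^M(\mr^{n+1})\subset C^{m+n+3}$. Define
\begin{gather*}
\mch_j=\{v\in H^M(\mr^{n+1}):\ L_j(x^\sigma v)=0\text{ in }\Omega_j\cap\{x>0\}\},\\
B_jv=(\p_x^kv|_{U_j})_{k<m}\in Y_j=H^{n+3}(U_j)^m,\qquad J_jv=\zeta_j(y)\sum_{k<m}\frac{x^k}{k!}\p_x^kv(0,y),
\end{gather*}
where $\zeta_j\in C_0^\infty(U_j)$ equals one near $U_j\cap\{\phi_j\geq2\eta-\pi\}$. The operator $x^{-\sigma}L_jx^\sigma$ has smooth coefficients and preserves the order of vanishing at $x=0$. So Taylor's formula shows that $u=x^\sigma(v-J_jv)$ satisfies
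\[
\|u\|_{\pi-2\eta}\leq C\|v\|,\qquad\|L_ju\|_{\pi-2\eta}=\|L_j(x^\sigma J_jv)\|_{\pi-2\eta}\leq C\|B_jv\|.
\]
Let $S_jv=(B_jv,x^{-N}u|_{V_j})\in Y_j\oplus L^2(V_j)$. Optimizing \eqref{three} in $\tau$, with $\alpha'=\pi-3\eta$, gives \eqref{holder} with $\theta_j=1-\alpha_j/(\pi-3\eta)$, uniformly for small $\ell$. By our choices $\theta_1+\theta_2>1$.

Now let $v_j=(xx')^{-\sigma}G_j$ in the dilated coordinates. Let $A_1(z)$ be the jet $B_2v_1(z,\cdot)$ for $z$ near $\overline{\Omega_1}$, and let $A_2(z')=B_1v_2(\cdot,z')$ for $z'$ near $\overline{\Omega_2}$. Cut off and extended across the boundary, these belong to $\mch_1\otimes Y_2$ and $Y_1\otimes\mch_2$, and their norms are $O(\ell^{-C})$ by \eqref{green}. Hypothesis (2) is the compatibility condition of Lemma \ref{cross}.

The vector $S_jv$ controls $x^\sigma v$ on compact subsets of $V_j\cap\{x>0\}$. Hence $(xx')^\sigma K_l$ converges there to a solution $K$ of both equations. The last two limits in Lemma \ref{cross} identify the Taylor polynomials that are subtracted in $S_2$ and $S_1$. They give
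\[
\|(K-G_1)(z,\cdot)\|_{\alpha_2}\leq C\ell^{-C},\qquad\|(K-G_2)(\cdot,z')\|_{\alpha_1}\leq C\ell^{-C}
\]
for $z$ near $p$ and $z'$ near $p'$. Thus $K$ is admissible at all pairs near $(p,p')$.

Finally, $L_{2,z'}(K-G_1)=(L_1-L_2)_{z'}G_1$ has norm $O(\ell^\infty)$ by hypothesis (1). Apply \eqref{three} with $\alpha''=\alpha_2$ and $\tau=k\log(1/\ell)$, for arbitrary $k$. This shows that $K-G_1=O(\ell^\infty)$ near $(p,p')$, and elliptic estimates give the same for its derivatives.
\end{proof}

We replace $K$ by its real part. If $u$ is a real solution of $L_1u=0$ in a small ball about $z'$, define
\begin{equation}\label{transfer}
(Tu)(z')=T_{z'}u=\int K(z,z')\,L_1(\zeta u)(z)\,\dvol_g(z).
\end{equation}
Here $\zeta$ is supported in that ball, and equals one on a smaller closed ball outside of which $K(\cdot,z')$ is defined. By Green's formula $T_{z'}u$ does not depend on $\zeta$. Taking $\zeta$ locally independent of $z'$, we see that $L_2Tu=0$. Replacing $K$ by $\re G_1$ in \eqref{transfer} gives $u(z')$. Hence $T_{z'}$ differs by $O(x^\infty)$ from evaluation at $z'$, on solutions in a ball of any fixed radius.

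Next we normalize the first moments of $T$. On a ball of small fixed radius, $L_1$ is, after rescaling, a small perturbation of the Euclidean Laplacian. Solve Dirichlet problems whose data are the harmonic polynomials of degree at most two. This gives $\eps_0>0$ and solutions $u_p^i$ on $B(p,\eps_0)$, depending smoothly on $p$ and with uniformly bounded derivatives, with the following property. At every point of the ball their $2$-jets form a uniformly nondegenerate basis of the $2$-jets annihilated by $L_1$. Taking linear combinations we arrange that, at $p$,
\[
u^0_p=1,\quad du^0_p=0,\qquad u^i_p=0,\quad du^i_p=dz^i/x\quad(1\leq i\leq n+1).
\]

\begin{prop}\label{normalize}
There are a diffeomorphism $F=\Id+O(x^\infty)$, functions $a,b=1+O(x^\infty)$, and a new real kernel $K$, defined on sets $\{x'<x_\eps,\ \eps<d<\frac12\}$, with the following properties. Set
\[
\widetilde L=b\,a^{-1}(F^*L_2)\,a,\qquad H=\widetilde L-L_1,\qquad w=K-G_0.
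\]
Then $L_{1,z}K=\widetilde L_{z'}K=0$, both $w$ and the coefficients of $H$ are $O(x^\infty)$, and the principal part of $H$ has zero $g$-trace. The operator \eqref{transfer} defined by the new kernel satisfies $\widetilde LTu=0$ and
\begin{equation}\label{moments}
T_pu_p^i=u_p^i(p)\quad(0\leq i\leq n+1),\qquad K(z,z')=T_{z'}G_0(z,\cdot).
\end{equation}
\end{prop}

\begin{proof}
The system $T_{z'}u_p^i=0$, $1\leq i\leq n+1$, is an $O(x^\infty)$ perturbation of $u_p^i(z')=0$, which has the nondegenerate solution $z'=p$. Let $z'=F(p)$ be its solution near $p$, and let $a(p)=T_{F(p)}u_p^0$. The trace condition determines $b$. Replace $T_p$ by $a(p)^{-1}T_{F(p)}$, and define the new kernel by the second formula in \eqref{moments}. Since $\int G_0(z,\cdot)L_1(\zeta u)(z)\,\dvol_g(z)=\zeta u$, formula \eqref{transfer} with the new kernel gives the new $T$. The other assertions follow from the properties of $T$ noted above.
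\end{proof}

\section{An Energy Estimate for the Mixed Kernel}\label{energy}

Our aim is to show that $H=0$ near $0$. Dilate by $\ell$ at $0$, and keep the notation $(x,y)$ for the new coordinates. On $\{0<x<\frac1{10},\ |y|<3\}$ define
\begin{gather*}
s=x-x^2+10^{-3}(|y|^2-1),\qquad\mcu_k=\{s<10^{-3}k\},\qquad\kappa=\tfrac1{100(n+1)},\\
r=r_\tau=\delta\,\omega_\tau(s)^{1/\kappa},\qquad\omega_\tau(s)=\tau^{-1}\log(1+e^{\tau s}),\qquad\tau\geq1.
\end{gather*}
The function $\omega_\tau$ is increasing and log-concave in $s$, is less than $1$ here, and decreases to $\max(s,0)$ as $\tau\to\infty$. In particular $r_\tau\to0$ on $\mcu_0$. The number $\delta$ will be small, and $\ell$ will be small depending on $\delta$. The constants $C$ and $c$ do not depend on $\delta$, $\ell$ or $\tau$, and $o(1)$ refers to $\delta\to0$.

By scaling, $|\p_s^k\log\omega_\tau|\leq C_k\omega_\tau^{-k}$. Hence
\begin{equation}\label{slow}
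|\nabla^k\log r|_g\leq C_kr^{-k\kappa}.
\end{equation}
We make the conformal change by $-\log r$, and denote its results by hats. Thus $\hat g=r^{-2}g$ and $\hat w=(r(z)r(z'))^{\frac{n-1}2}w$.

\begin{lemma}\label{curv}
The sectional curvatures of $\hat g$ lie between $-Cr^{2-2\kappa}$ and $-r^2/4$, and the potential of $\hat L_1$ is $O(r^{2-2\kappa})$.
\end{lemma}

\begin{proof}
Only the bound $-r^2/4$ does not follow at once from \eqref{slow}. Write $\hat g=e^{2\psi}\bar g$, where $\bar g=x^2g$ and $\psi=-\log(xr)$. The curvature of a plane $\Pi$ is
\[
-e^{-2\psi}\left(\tr_\Pi\Hess\psi+|\nabla\psi|^2_{\Pi^\perp}-\operatorname{sec}_{\bar g}(\Pi)\right),
\]
with the right side computed in $\bar g$. Let $\varsigma=\p_s\log r>0$, and suppose first that $\bar g$ is Euclidean. Then $-d\psi=dx/x+\varsigma\,ds$ makes an angle less than $10^{-2}$ with $dx$, and by log-concavity
\[
\Hess\psi\geq x^{-2}dx^2+\varsigma\,(2dx^2-0.002\,dy^2).
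\]
If the angle between $\p_x$ and $\Pi$ is at most $\frac\pi4$, the trace is at least $\frac12x^{-2}+0.9\varsigma$. Otherwise the trace is at least $-0.004\varsigma$, while $|\nabla\psi|^2_{\Pi^\perp}\geq\frac13(x^{-1}+0.8\varsigma)^2\geq\frac13x^{-2}+5\varsigma$. For small $\ell$, the Christoffel symbols and curvature of $\bar g$ contribute only a small multiple of $x^{-1}+\varsigma$. So the bracket is at least $\frac14x^{-2}$ in both cases.
\end{proof}

Let $\rho=\rho_\tau(z,z')$ be the $\hat g$-distance, and let $R=r(z')^{-2/3}$. For $z'\in\mcu_5$ and $0<\rho\leq10R$, \eqref{slow} shows that $r(z)/r(z')=1+o(1)$ and that $\rho$ is smooth. For a vector $V=(V_1,V_2)$ at $(z,z')$, let $V_j^\perp$ be the components normal to the geodesic joining $z'$ to $z$, and let $\mathcal P$ be parallel transport along it. Let $J$ be the Jacobi field with end values $V_2^\perp$ and $V_1^\perp$. The second variation formula and Lemma \ref{curv} give
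\begin{equation}\label{convex}
\Hess\rho(V,V)\geq\int_0^\rho\Big(|J'|^2+\frac{r^2}5|J|^2\Big)\geq c\left(\rho^{-1}|V_1^\perp-\mathcal PV_2^\perp|^2+r^2\rho\,|V^\perp|^2\right).
\end{equation}
By Hessian comparison, $\Hess\rho\leq C/\rho$. Moreover the Hessian of $\rho$ in either variable alone is $\rho^{-1}+O(r^{2-2\kappa}\rho)$ on normal vectors.

Let $|H|_1$ be the sum of the $g$-norms of the coefficients of $H$ and of their first covariant derivatives. Consider the statement
\begin{equation}\tag{$P_\tau$}
\begin{gathered}
K\text{ extends as a solution to }\{z'\in\mcu_5,\ \rho_\tau>1,\ d<\tfrac12\},\\
\text{and }\ |H|_1\leq r_\tau^{\frac{n+2}2}\ \text{ on }\mcu_5.
\end{gathered}
\end{equation}
The extension is unique, by unique continuation in $z$. If $(P_\tau)$ holds, we may take $\zeta$ in \eqref{transfer} to be a function of $\rho$ passing from $1$ to $0$ in $3<\rho<4$. Then \eqref{moments} remains valid for $\rho>5$, again by unique continuation in $z$. Put
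\[
\mcn(z')^2=\int_{3<\rho<4}\hat w(z,z')^2\,\dvol_{\hat g}(z).
\]

\begin{prop}\label{est}
If $(P_\tau)$ holds, then $\displaystyle\int_{\mcu_3}r^{1-n}\mcn^2\,\dvol_g\leq C$.
\end{prop}

We begin with the dependence on $z$ for fixed $z'$. Replacing $K$ by $w$ in \eqref{transfer} gives $|T_{z'}u-u(z')|\leq C\mcn\sup_{\rho<5}|u|$. Subtract from $u$ the combination of $u^0_{z'},\dots,u^{n+1}_{z'}$ that has the same $1$-jet at $z'$. By \eqref{moments},
\begin{equation}\label{taylor}
|T_{z'}u-u(z')|\leq Cr^2\mcn(z')\,\|u\|_{C^2(\{\rho<5\})},
\end{equation}
where the norm is taken in $g$. By hypothesis (3) and elliptic estimates, $G_0$ and its derivatives of order at most two are $O(d^{-n-1})$.

In the rest of this section norms, derivatives and integrals refer to $\hat g$, and we write $w$ for $\hat w$. Taking $u=G_0(z,\cdot)$ in \eqref{taylor}, we find that
\begin{equation}\label{far}
|w|+\rho|\nabla_zw|\leq C\mcn\rho^{-n-1},\qquad20\leq\rho\leq10R.
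\end{equation}
Let $\chi=\max(\rho-2,0)$.

\begin{lemma}\label{rellich}
There is a constant $R_0$ such that $I(z')=\int_{\rho<2R_0}\chi|\nabla_z^\perp w|^2\,dz$ satisfies
\[
\mcn^2+\int_{\rho<10R}\chi\rho\left(|\nabla_zw|^2+\rho^{-2}w^2\right)dz\leq CI(z').
\]
\end{lemma}

\begin{proof}
Let $R_0\geq20$. Multiply $\hat L_{1,z}w=0$ by $k(\rho)\p_\rho w$, where $k=\chi^2\rho^{n-1}$ for $\rho\leq R_0$ and $k$ is cut off in $R_0<\rho<2R_0$. Integration by parts gives
\[
\int\Big(k'-\frac{n+o(1)}\rho k\Big)(\p_\rho w)^2\leq C\int\Big(|k'|+\frac k\rho\Big)|\nabla_z^\perp w|^2+o(1)\int k|w\,\p_\rho w|.
\]
For $\rho\leq R_0$ the coefficient on the left is at least $\frac12\chi\rho^{n-1}$. For $\rho\geq R_0$ we use \eqref{far}. Thus
\[
Q:=\int_{\rho<R_0}\chi\rho^{n-1}(\p_\rho w)^2\leq C_{R_0}I+CR_0^{-3}\mcn^2+o(1)\int_{2<\rho<2R_0}w^2,
\]
with $C$ independent of $R_0$. Integrating $\p_\rho w$ inward from $R_0$, in polar coordinates,
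\[
\int_{S^n}w(\rho,\theta)^2d\theta\leq CR_0^{-2n-2}\mcn^2+CQ\int_\rho^\infty\frac{dt}{(t-2)t^{2n-1}},\qquad2<\rho<R_0.
\]
The last integral converges, and is only logarithmically singular at $\rho=2$. Hence $\mcn^2\leq CQ+CR_0^{-2n-2}\mcn^2$ and $\int_{2<\rho<2R_0}w^2\leq C_{R_0}(Q+\mcn^2)$. Choosing $R_0$ large and then $\delta$ small, we get $Q+\mcn^2\leq CI$. This bounds the integral in the statement over $\rho<R_0$, and \eqref{far} bounds the rest.
\end{proof}

\begin{proof}[Proof of Proposition \ref{est}]
We work on the product, with the Levi-Civita connection of $\hat g\oplus\hat g$, in the region $2\leq\rho\leq10R$. Let $\tilde g$ be the metric given by the principal symbol of the conformally changed $\widetilde L$. By $(P_\tau)$ and \eqref{slow},
\begin{equation}\label{metrics}
|\tilde g-\hat g|\leq Cr^{3/2},\qquad|\nabla\tilde g|\leq Cr^{5/2-\kappa}.
\end{equation}
Define the indefinite tensor $\gamma$ and two vector fields by
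\[
\gamma=\hat g^{-1}\oplus\left(-|d_{z'}\rho|_{\tilde g}^{-2}\,\tilde g^{-1}\right),\qquad Z=\gamma\,d\rho,\qquad V=\gamma\,dw.
\]
The scalar factor is chosen so that $Z\rho=0$. Note also that $V\rho=Zw$. The tensor $\gamma$ differs by $O(r^{3/2})$ from the parallel tensor $\gamma_0=\hat g^{-1}\oplus(-\hat g^{-1})$. For every vector $Y$,
\begin{equation}\label{dgamma}
|\nabla_Y\gamma|\leq Cr^{5/2-\kappa}|Y|+Cr^{3/2}|\Hess\rho(Y,\cdot)|.
\end{equation}
In particular $|\nabla\gamma|\leq Cr^{3/2}\rho^{-1}$. Before the conformal change we had $L_{1,z}w=0$ and $\widetilde L_{z'}w=-H_{z'}G_0$. Subtracting the two equations, with the factor appearing in $\gamma$, gives the ultrahyperbolic equation
\begin{equation}\label{ultra}
\dv V=O\left(r^{3/2}\rho^{-1}|\nabla w|+r^{2-2\kappa}|w|+|H|_1\rho^{-n-1}\right).
\end{equation}

Let $\zeta=\zeta_1(s(z'))\zeta_2(\rho/R)$, where $0\leq\zeta_j\leq1$, the first factor is one on $\mcu_3$ and zero outside $\mcu_4$, and $\zeta_2$ is one on $[0,1]$ and zero beyond $2$. Multiply \eqref{ultra} by $-\zeta\chi Zw$ and integrate. There is no contribution from $\rho=2$, where $\chi=0$. There is none from $x=0$ either, since for fixed $\tau$ we have $\inf r>0$, and so $w=O(x^\infty)$. For the same reason all integrals below are finite. Using $Z\rho=0$, we obtain
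\begin{multline}\label{morawetz}
\int\zeta\left((Zw)^2+\chi\Hess\rho(V,V)\right)=-\int\zeta\chi\,(Zw)\dv V+O\Big(\int\chi|d\zeta||\nabla w|^2\Big)\\
+\int\zeta\chi\Big(\tfrac12(\dv Z)\gamma(dw,dw)+\tfrac12(\nabla_Z\gamma)(dw,dw)-(\nabla_V\gamma)(d\rho,dw)\Big).
\end{multline}
Let $\mcd=V_1-\mathcal PV_2$. Its component along the geodesic is $Zw$, and $V_1=\nabla_zw$. By \eqref{convex},
\begin{equation}\label{positive}
(Zw)^2+\chi\Hess\rho(V,V)\geq c\chi\left(\rho^{-1}|\mcd|^2+r^2\rho|\nabla_z^\perp w|^2\right).
\end{equation}

We now estimate the right side of \eqref{morawetz}. Since $0\leq\Hess\rho\leq C/\rho$, we have $|\Hess\rho(V,\cdot)|^2\leq C\rho^{-1}\Hess\rho(V,V)$. The field $\gamma_0d\rho$ slides both points along their geodesic, so it lies in the kernel of $\Hess\rho$. Hence \eqref{dgamma} gives
\begin{align*}
|(\nabla_V\gamma)(d\rho,dw)|&\leq Cr^{5/2-\kappa}|\nabla w|^2+Cr^{3/2}\rho^{-1/2}\Hess\rho(V,V)^{1/2}|\nabla w|,\\
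|(\nabla_Z\gamma)(dw,dw)|&\leq C(r^{5/2-\kappa}+r^3\rho^{-1})|\nabla w|^2.
\end{align*}
In $\dv Z$ the terms $n/\rho$ coming from the two variables cancel. Also $\gamma(dw,dw)=|V_1|^2-|V_2|^2+O(r^{3/2}|\nabla w|^2)$. So
\[
|(\dv Z)\gamma(dw,dw)|\leq C(r^{2-2\kappa}\rho+r^{3/2}\rho^{-1})\left(|\mcd||\nabla w|+r^{3/2}|\nabla w|^2\right).
\]
Apply the Cauchy--Schwarz inequality to these terms and to \eqref{ultra}, and absorb the factors $Zw$, $\mcd$ and $\Hess\rho(V,V)^{1/2}$ into the left side of \eqref{morawetz}. As $\rho\leq2r^{-2/3}$ on the support of $\zeta$, we have $r^{4-4\kappa}\rho^2\leq Cr^{9/4}$. What remains is therefore bounded by
\[
C\zeta\chi r^{9/4}\rho\left(|\nabla w|^2+\rho^{-2}w^2\right)+C\zeta|H|_1^2\rho^{-2n}.
\]
Here $|\nabla w|\leq C(|\nabla_zw|+|\mcd|)$, and the part containing $\mcd$ is absorbed by \eqref{positive}, because $r^{9/4}\rho^2=o(1)$. By Lemma \ref{rellich}, the integral in $z$ of the rest is at most $Cr^{9/4}I+C|H|_1^2|\log r|$.

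It remains to treat $d\zeta$. Outside $\mcu_2$, $r$ is bounded below by a positive number that depends only on $\delta$. There $w$ and $H$ are $O((\ell x)^\infty)$ uniformly in $\tau$. So, if $\ell$ is small, the points $z'\notin\mcu_2$ contribute at most $1$ to each of our integrals. Over $\mcu_2$ we have $\chi|d\zeta|\leq C$, and $d\zeta$ is supported in $R\leq\rho\leq2R$. Apply Caccioppoli's inequality to the sum of the two equations, with a cutoff whose gradient is $O(R^{-1})$, and then use \eqref{far}. This gives
\[
\int_{\substack{z'\in\mcu_2\\ R\leq\rho\leq2R}}|\nabla w|^2\leq C\int_{\substack{z'\in\mcu_3\\ R/2\leq\rho\leq4R}}\left(R^{-2}w^2+R^{-2n}|H|_1^2\right)\leq C\int_{\mcu_3}\left(R^{-n-3}\mcn^2+|H|_1^2\right),
\]
and $R^{-n-3}\mcn^2\leq Cr^{8/3}I$. Altogether,
\[
\int_{\mcu_3}r^2I\,\dvol_{\hat g}\leq C\int_{\mcu_3}\left(r^{9/4}I+|H|_1^2|\log r|\right)\dvol_{\hat g}+C.
\]
The first term on the right is absorbed. We have $\dvol_{\hat g}=r^{-n-1}\dvol_g$, and by $(P_\tau)$,
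\[
|H|_1^2|\log r|\,r^{-n-1}\leq C|H|_1^{1/(n+2)}.
\]
The right side vanishes to infinite order at $x=0$, and its integral is at most $1$ for small $\ell$. Since $\mcn^2\leq CI$, the proposition is proved.
\end{proof}

\section{The Proof of Theorem \ref{local}}\label{plocal}

For small $\ell$, $(P_1)$ follows from Proposition \ref{normalize}. The functions $r_\tau$ decrease as $\tau$ increases, and $r_{\tau'}/r_\tau\to1$ uniformly as $\tau'\to\tau$. So the set of $\tau$ for which $(P_\tau)$ holds is a closed interval. The next two lemmas show that it is also open in $[1,\infty)$.

\begin{lemma}\label{improve}
If $(P_\tau)$ holds, then $|H|_1\leq\frac12r_\tau^{\frac{n+2}2}$ on $\mcu_5$.
\end{lemma}

\begin{proof}
Outside $\mcu_2$ this holds because $\ell$ is small. Let $p\in\mcu_2$, $r=r(p)$, and let $u$ be one of the solutions $u_p^i$. The ball $B(p,r^{2\kappa})$ lies in $\mcu_3$, and by \eqref{slow} the function $r_\tau$ is comparable to $r$ on it. With norms now taken in $g$, \eqref{taylor} and Proposition \ref{est} give
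\[
\|Tu-u\|_{L^2(B(p,r^{2\kappa}))}\leq Cr^{\frac{n+3}2}.
\]
On the other hand, \eqref{transfer} with a cutoff of fixed size bounds $Tu-u$ in every $C^M(B(p,\eps_0/4))$, independently of $\tau$. Rescale $B(p,r^{2\kappa})$ to unit size and interpolate between $L^2$ and $C^M$, with $M$ large. The rescaling loses a factor $r^{-\kappa(n+7)}\leq r^{-1/25}$, so
\[
\|Tu-u\|_{C^3(B(p,r^{2\kappa}))}\leq Cr^{\frac{n+3}2-\frac14}.
\]
Since $Hu=-\widetilde L(Tu-u)$, the same bound holds for $Hu$ in $C^1$.

The $2$-jets of the $u_p^i$ span the hyperplane annihilated by $L_1$. By the trace condition, $H$ annihilates the jet with zero value, zero gradient and Hessian $g$, which is transversal to that hyperplane. The coefficients of $H$ are therefore combinations of the $Hu_p^i$ with uniformly smooth coefficients. Hence $|H|_1(p)\leq Cr^{\frac{n+2}2+\frac14}$, which suffices if $\delta$ is small.
\end{proof}

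\begin{lemma}\label{extend}
If $(P_\tau)$ holds, then $K$ extends to $\{z'\in\mcu_5,\ \rho_\tau>1-\eps,\ d<\frac12\}$ for some $\eps>0$.
\end{lemma}

\begin{proof}
If $z'\notin\mcu_2$, or if $x'$ is small depending on $\tau$, the extension is provided by Proposition \ref{normalize}. The remaining pairs $(p,p')$ with $\rho=1$ lie in a compact set. At such a pair, \eqref{convex} gives $\Hess\rho(V,V)\geq cr^2|V^\perp|^2$. Choose $\phi_1$ near $p$ and $\phi_2$ near $p'$, vanishing at these points, such that at these points
\[
d\phi_1=d_z\rho,\qquad d\phi_2=d_{z'}\rho,\qquad\Hess_{\hat g}\phi_j=cr^2\left(\tfrac12(\hat g-d\phi_j^2)-\tfrac14d\phi_j^2\right).
\]
Then $\rho-1-\phi_1-\phi_2$ has a strict local minimum, equal to zero, at $(p,p')$. So $K$ is defined on $\{\phi_1+\phi_2>0\}$ near that point.

The trace of $\Hess_{\hat g}\phi_j$ on planes containing the gradient is $cr^2/4$. By \eqref{metrics}, the corresponding trace for $\phi_2$ and $\tilde g$ is at least $cr^2/4-Cr^{5/2-\kappa}>0$. Hence $\phi_1$ and $\phi_2$ are Carleman weights for $L_1$ and $\widetilde L$, and Lemma \ref{hartogs} extends $K$ near $(p,p')$. These local extensions agree with $K$ and with one another, by unique continuation in $z$ along the geodesics issuing from $z'$.
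\end{proof}

Thus $(P_\tau)$ holds for all $\tau$. Letting $\tau\to\infty$ we find that $H=0$ on $\mcu_0$, that is, $F^*L_2=a\,b^{-1}L_1a^{-1}$ near $0$. Define $f=O(x^\infty)$ by $b=e^{2f}$. Comparing principal symbols gives $F^*g_2=e^{2f}g_1$. Moreover $F^*L_2$ is the conjugate of $L_1^f$ by the function $ae^{\frac{n-1}2f}$. Both operators are $\Delta_{e^{2f}g_1}$ plus a potential, so comparing first order terms shows that this function is constant. Hence $F^*L_2=L_1^f$, and Theorem \ref{local} is proved. \qed

\section{The Inverse Problem}\label{inverse}

We now prove Theorem \ref{main}. Let $L_j=\Delta_{g_j}-\La$, let $G_j$ be the resolvent kernels of section \ref{state}, and fix $y_0\in\Gamma$.

We will often use the following remark. Suppose that $L=\Delta_g+q$, with $q=-\La$ at $x=0$, and that $L(x^\sigma v)=0$ with $v$ smooth. Then the Taylor series of $v$ at $x=0$ is determined by $v|_{x=0}$ and the Taylor series of $L$, because the indicial factors $k(2\sigma-n+k)$, $k\geq1$, do not vanish. By Corollary \ref{uc}, $v|_{x=0}$ determines $v$ near the boundary.

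\subsection{The Taylor series at the boundary}

A conformal change by a smooth $f$ that vanishes on the boundary, followed by a return to the form \eqref{normal} with the same $h_0$, does not alter the scattering matrix.

\begin{prop}\label{jets}
After multiplying $x_2$ by a constant that leaves $A_2(\la)$ unchanged, and making such a conformal change on $X_2$, the hypotheses of Theorem \ref{local} hold at $y_0$, in the respective coordinates \eqref{normal}.
\end{prop}

\begin{proof}
Let $L=\Delta_g+q$ be obtained from $L_1$ or $L_2$ by such a change. For $\xi\neq0$ and $t=\tau x$, Taylor expansion gives
\[
e^{-i\tau y\cdot\xi}Le^{i\tau y\cdot\xi}\sim\sum_{j\geq0}\tau^{-j}P_j,\qquad P_0=-(t\p_t)^2+nt\p_t+t^2|\xi|_{h_0}^2-\La.
\]
For $j\geq1$, $P_j$ is a differential operator in $t\p_t$ and $\p_y$ whose coefficients are polynomials in $t$ divisible by $t$. Let $\mathcal E$ be the space of functions $a(t,y)$ that lie in $t^{\frac n2+i\la}C^\infty+t^{\frac n2-i\la}C^\infty$ near $t=0$ and decay exponentially, with all derivatives, as $t\to\infty$. Denote their two leading coefficients by $a^\pm(y)$.

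Let $b$ be the multiple of $t^{n/2}K_{i\la}(|\xi|t)$ with $b^+=1$, where $K_{i\la}$ is the modified Bessel function. Then $P_0b=0$ and $b^-=c(\la)|\xi|_{h_0}^{-2i\la}$, with $c(\la)\neq0$. For $e\in t\mathcal E$, variation of constants gives a unique $a\in\mathcal E$ with $P_0a=e$ and $a^+=0$. By Green's formula, $a^-$ is a fixed nonzero multiple of $\int_0^\infty e\,b\,t^{-n-1}dt$.

For $\zeta\in C_0^\infty(\Gamma)$ supported near $y_0$, put $a_0=\zeta b$ and solve $P_0a_j=-\sum_{l=1}^jP_la_{j-l}$ with $a_j^+=0$. The function
\[
u=\tau^{-\frac n2-i\la}e^{i\tau y\cdot\xi}\sum_{j<J}\tau^{-j}a_j(\tau x,y),
\]
cut off in $x$, satisfies $|Lu|\leq C\tau^{1-J}x^{\frac n2+1}$. Exact solutions with incoming data $\varphi$ are bounded by $Cx^{n/2}\|\varphi\|_{C^M}$ for a fixed $M$. Pairing $u$ with them by Green's formula, we see that
\[
A(\la)(\zeta e^{i\tau y\cdot\xi})=\tau^{-2i\la}e^{i\tau y\cdot\xi}\sum_{j<J}\tau^{-j}a_j^-+O(\tau^{1-J})
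\]
in the dual of $C^M$. As $J$ is arbitrary, the two scattering matrices give the same coefficients $a_j^-$.

For $j=0$ this says that $|\xi|_{h_0}^{2i\la}$ is the same for both metrics. So near $y_0$ the two boundary metrics differ by a factor $e^{2\pi l/\la}$, $l\in\mathbb Z$. By \eqref{scat}, multiplying $x_2$ by $e^{\pm\pi l/\la}$ does not change $A_2(\la)$. We may thus assume that the boundary metrics agree near $y_0$.

Suppose inductively that, for some $k\geq1$,
\[
h_2-h_1=x^k\Theta+O(x^{k+1}),\qquad q_2-q_1=x^kW+O(x^{k+1}).
\]
Make the conformal change by $x^k\omega(y)$ on $X_2$. The new coordinates \eqref{normal} are $x+x^{k+1}\omega/k+O(x^{k+2})$ and $y+O(x^{k+2})$. The terms of $h_2$ and $q_2$ of order less than $k$ are unchanged, and $2(1+1/k)\omega h_0$ is added to $\Theta$. We choose $\omega$ so that $\tr_{h_0}\Theta=0$.

The operators $P_j$ for the two manifolds now agree for $j<k$, and for $j=k$ they differ by $t^k(W-t^2\Theta(\xi,\xi))$, with indices raised by $h_0$. Equality of the $a_k^-$ gives, for $|\xi|=1$,
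\[
\int_0^\infty t^{k-1}\left(W-t^2\Theta(\xi,\xi)\right)K_{i\la}(t)^2\,dt=0.
\]
Since $K_{i\la}$ is real, $\Theta=c_kWh_0$ with $c_k>0$. Taking the trace shows that $W=0$ and $\Theta=0$. Borel's lemma now provides one conformal change for which hypothesis (1) of Theorem \ref{local} holds.

By (R3), $v_1=v_2$ at $x=x'=0$, and the remark above, applied in each variable, gives hypothesis (2). By (R2), hypothesis (3) holds with $G_0=\re G_1$.
\end{proof}

We return to the original metrics. Theorem \ref{local} gives a diffeomorphism $\Psi$ between neighborhoods of $y_0$, equal to the identity on the boundary, and a function $f$ vanishing on the boundary, such that
\begin{equation}\label{match}
\Psi^*g_2=e^{2f}g_1,\qquad\Psi^*L_2=L_1^f.
\end{equation}
The kernels $\Psi^*G_2$ and $G_1^f$ have the same leading coefficient at $x=x'=0$. Using the remark above in each variable, and then unique continuation, we get
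\begin{equation}\label{kernels}
G_2(\Psi z,\Psi z')=G_1^f(z,z')
\end{equation}
for $z\neq z'$ in the interior $W_0$ of a connected neighborhood of $y_0$.

\subsection{Continuation into the interior}

A \emph{match} is a local diffeomorphism $\Psi:W\to\mathring X_2$, defined on a connected open set $W\supset W_0$ of $\mathring X_1$, which extends the map just constructed and satisfies \eqref{match} for some $f$. For a match, \eqref{kernels} holds on $W\times W$. This follows by unique continuation in one variable at a time, since the complement of a discrete set in $W$ is connected. Comparing poles then shows that $\Psi$ is injective.

Functions $G_2(p,\cdot)$ with different poles $p$ cannot be proportional on an open set. So \eqref{kernels}, with $z'\in W_0$, determines $\Psi z$. Hence any two matches agree where both are defined, and there is a maximal match $(\Psi,W)$.

\begin{lemma}\label{bounded}
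The function $f$ is bounded. There are smooth complete metrics $g_j'$ on $\mathring X_j$ such that $\Psi^*g_2'=g_1'$.
\end{lemma}

\begin{proof}
If $n=1$, the potential of $L_1^f$ is $-\La e^{-2f}$. So \eqref{match} forces $f=0$, and we take $g_j'=g_j$.

Let $n\geq2$, and let $\nu_j$ be the density of states \eqref{dos}. It is positive, since otherwise some $G_j(z,\cdot)$ would have leading coefficient zero and would vanish identically. By (R2), and elliptic estimates for the solution $\im G_j(\cdot,z')$, it tends at $\p X_j$ to the positive value it has on $\mathbb H^{n+1}$. So $\nu_j$ lies between two positive constants. Taking imaginary parts in \eqref{kernels} gives
\begin{equation}\label{factor}
e^{(n-1)f}=\nu_1/\Psi^*\nu_2.
\end{equation}
Thus $f$ is bounded, and we take $g_j'=\nu_j^{2/(n-1)}g_j$.
\end{proof}

\begin{prop}\label{global}
$W=\mathring X_1$, and $\Psi$ is a diffeomorphism onto $\mathring X_2$.
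\end{prop}

\begin{proof}
Suppose that $W\neq\mathring X_1$. Then there is a $g_1'$-ball $\mathcal B\subset W$, of radius less than the injectivity radius at its center, with a point $p\in\p\mathcal B\setminus W$. On $\mathcal B$ the map $\Psi$ is linear in exponential coordinates. Since $g_2'$ is complete, $\Psi|_{\mathcal B}$ has a smooth extension $\widetilde\Psi$ to a neighborhood of $\overline{\mathcal B}$, which is a diffeomorphism near $p$. The function $f|_{\mathcal B}$ has a smooth extension $\tilde f$, given by \eqref{factor} or by zero.

Pull back $(g_2,L_2,G_2)$ by $\widetilde\Psi$, and make the conformal change by $-\tilde f$. Near $p$, the result agrees with $(g_1,L_1,G_1)$ on $\overline{\mathcal B}$. Let $(x,y)$ be $g_1$-normal coordinates for $\p\mathcal B$ at $p$, with $x>0$ outside $\overline{\mathcal B}$. In $\{x>0\}$ make the conformal change by $-\log x$ on both sets of data.

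Hypotheses (1) and (2) of Theorem \ref{local} then hold, with $\sigma=\frac{n-1}2$. For (3), take the Dirichlet Green function of $L_1$ on a small smooth domain that coincides with $\{x>0\}$ near $p$. It is $O(xx'|z-z'|^{-n-1})$, so its conformal change is bounded on the required set.

The map $F$ given by Theorem \ref{local} is $\Id+O(x^\infty)$, so it extends smoothly to $\mathcal B$ as the identity. The conformal factors extend in the same way. Therefore $\widetilde\Psi\circ F$ satisfies \eqref{match} on a connected neighborhood $W'$ of $p$, and it equals $\Psi$ on $W'\cap\mathcal B$. By unique continuation it satisfies \eqref{kernels} for $z\in W'$ and $z'\in W_0$, and hence it agrees with $\Psi$ on all of $W'\cap W$. This contradicts maximality.

So $\Psi$ is an injective local isometry from the complete manifold $(\mathring X_1,g_1')$ into the connected manifold $(\mathring X_2,g_2')$. Such a map is onto.
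\end{proof}

\subsection{The conformal factor and the boundary}

We claim that $f=0$. This is already known if $n=1$. For $n\geq2$, \eqref{match} says that $u=e^{\frac{n-1}2f}$ satisfies
\[
\Delta_{g_1}u=\La\left(u-u^{\frac{n+3}{n-1}}\right).
\]
By Lemma \ref{bounded}, $u$ lies between two positive constants. The function $u+\eps\log x_1$ attains its maximum in the interior, and $\Delta_{g_1}\log x_1$ is bounded. Evaluating the equation at the maximum and letting $\eps\to0$ gives $\sup u\leq1$, because $\La>0$. In the same way the minimum of $u-\eps\log x_1$ gives $\inf u\geq1$. So $\Psi$ is an isometry, and $\Psi^*G_2=G_1$.

Next we show that $\Psi$ is smooth up to the boundary. Let $z_k\to p_1\in\p X_1$. After passing to a subsequence, $\Psi z_k\to p_2\in\p X_2$. For $\varphi\in C_0^\infty(\mathring X_1)$, the function $u=\int G_1(\cdot,z')\varphi(z')\,\dvol_{g_1}(z')$ lies in $x_1^\sigma C^\infty(X_1)$, and $u\circ\Psi^{-1}$ lies in $x_2^\sigma C^\infty(X_2)$. By (R2), $E_j(\cdot,y)$ and its first derivatives in $y$ are linearly independent. So, for each $j$, the $1$-jet at $p_j$ of the leading coefficient takes all possible values as $\varphi$ varies.

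Hence, for a generic choice of $\varphi_0,\dots,\varphi_n$, the functions
\[
|u_0|^{2/n},\quad\re(u_1/u_0),\ \dots,\ \re(u_n/u_0)
\]
form a smooth boundary chart $\chi_1$ at $p_1$, and their compositions with $\Psi^{-1}$ form a smooth boundary chart $\chi_2$ at $p_2$. We may assume that both charts have the same half ball as image. The set of interior points of the first chart where $\Psi=\chi_2^{-1}\chi_1$ is open, closed and nonempty. So $\Psi$ extends smoothly near $p_1$. The same applies to $\Psi^{-1}$.

Finally, let $y\in\Gamma$. Since $\Psi^*G_2=G_1$, the function $\Psi^*E_2(\cdot,\Psi y)$ is a nonzero multiple of $E_1(\cdot,y)$. On the boundary near $y_0$ we have $\Psi=\Id$ and $\Psi^*x_2/x_1=1$. There, away from $y$, the leading coefficients of $E_1(\cdot,y)$ and $E_2(\cdot,y)$ are proportional, by (R3) and the hypothesis of the theorem. By unique continuation, $E_2(\cdot,\Psi y)$ and $E_2(\cdot,y)$ are proportional on $\mathring X_2$. But (R1) and (R2) show that $E_2(\cdot,y)$ is unbounded near $y$ and near no other point. So $\Psi y=y$, and the proof of Theorem \ref{main} is complete. \qed

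\end{document}
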